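\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{fullpage}
\usepackage{thmtools,thm-restate}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{example}{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\OPT}{\textup{\textsf{OPT}}}
\newcommand{\Bad}{\textup{Bad}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\problem}{\textsc{GenFailover}}
\newcommand{\samplefit}{\textup{\textsf{SampleFit}}}
\newcommand{\onebudget}{\textup{\textsf{OneBudget}}}

\title{Online Demand Scheduling with Arbitrary Failure Scenarios}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A data center must keep enough capacity to survive every failure that it plans for. We study the online assignment of demands when the failure scenarios are arbitrary and possibly exponentially many. The capacity needed is then a general monotone norm of the loads on $m$ locations. Polylogarithmic competitive ratios are known for special classes of norms, and the methods behind them have been conjectured to extend to all monotone norms.

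In the worst-case model we rule out any such extension: even randomized fractional algorithms have competitive ratio $\Omega(m^{1/3})$. When demands come in random order, or i.i.d.\ from an unknown distribution, we give an $O(\log^2 m)$-competitive algorithm for \emph{every} monotone norm, and show that this is optimal up to a factor $O(\log\log m)$. The core of the algorithm needs only that the cost is monotone and subadditive. It is $O(\log n\cdot\log(dn))$-competitive in random order for every such problem with $n$ demands and $d$ options per demand. Our upper bounds concern the cost of not knowing the future, and place no limit on running time.
\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}
\clearpage

\section{Introduction}

Cloud providers decide where to install hardware before they know what will be requested next, and each decision has to remain safe when parts of the power infrastructure go down. Mellou, Molinaro and Zhou~\cite{MMZ} formalized this in the \textsc{Failover} problem. There a demand can be connected to any pair of identical devices, and one device fails at a time. They gave a $(\frac12-o(1))$-competitive algorithm in the worst case and an asymptotically optimal one for i.i.d.\ demands.

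Their algorithms depend on all devices being interchangeable. In general, wiring limits where a demand can go, capacities differ, and one event can disable many devices that share a feed, a room or a maintenance schedule. The number of scenarios to protect against can then be exponential. This paper asks what an online algorithm can guarantee when nothing is assumed about these scenarios.

We call the resulting problem \problem. There are $m\ge2$ \emph{locations}, each standing for a device or a group of devices. Demands arrive one at a time. Demand $r$ has a size $s_{ri}\in[0,\infty]$ at each location $i$, and must be irrevocably assigned to an \emph{allowed} location, meaning one where its size is finite. Let $x\in\R^m_+$ be the vector of total sizes assigned to the locations. Each scenario gives constraints $\langle y,x\rangle\le1$ with $y\ge0$, one for each surviving device. The factor by which capacities must be scaled to satisfy all of them is
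\[
\|x\|=\max_y\,\langle y,x\rangle .
\]
Accordingly, we take $\|\cdot\|$ to be any \emph{monotone norm}, that is, $\|x\|\le\|x'\|$ whenever $|x|\le|x'|$ coordinatewise. The norm is known in advance and the goal is to minimize $\|x\|$. We write $\OPT$ for the offline optimum. Two special cases are useful to keep in mind.

\begin{enumerate}
\item (Paired devices) In~\cite{MMZ} the locations are pairs $uv$ of devices, and there is a failover capacity $B$. Their constraints say that $\|x\|\le1$, where $\|x\|$ is the maximum over $u$ of $\sum_v x_{uv}$ and $\frac1B(\sum_v x_{uv}+\max_v x_{uv})$.
\item (Shared reserve) A \emph{failure family} $\cF\subseteq2^{[m]}$, containing all singletons, lists the sets of locations that can fail together. A standby supply takes over the load of the failed locations, so it needs capacity $\|x\|_\cF=\max_{F\in\cF}\sum_{i\in F}x_i$.
\end{enumerate}

The next two examples use a shared reserve and demands of unit size.

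\begin{example}\label{ex:hedge}
There are four locations $a,b,c,d$, and the maximal scenarios are $\{a,c\}$ and $\{b,d\}$. The first demand is allowed on $a$ and $b$, and the second only on $c$.
\begin{itemize}
\item \textbf{Bad assignment.} Putting the first demand on $a$ requires a reserve of $2$.
\item \textbf{Good assignment.} Putting it on $b$ requires a reserve of $1$.
\end{itemize}
The two choices trade places if the second demand is allowed only on $d$.
\end{example}

This suggests hedging each decision at random. However, decisions may also need to be coordinated.

\begin{example}\label{ex:coordinate}
The locations form a $k\times k$ grid, and at most one location fails in each row. The $j$th of $k$ demands is allowed anywhere in column $j$.
\begin{itemize}
\item \textbf{Bad assignment.} Choosing an independent uniformly random row for each demand requires a reserve of $\Omega(k)$ in expectation.
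\item \textbf{Good assignment.} Choosing one uniformly random row for all demands requires a reserve of $1$.
\end{itemize}
\end{example}

The two assignments in Example~\ref{ex:coordinate} have the same marginals. So even when the whole input is known, one cannot simply find a good fractional solution and round it independently.

\subsection{Our results}

\problem{} is online load balancing on unrelated machines with a general monotone norm. Polylogarithmic ratios are known for $\ell_p$ norms~\cite{AAGKKV,AAFPW} and symmetric norms~\cite{KMS23}. Kesselheim, Molinaro and Singla~\cite{KMS24} explain such results through approximation by \emph{$p$-supermodular} norms. They conjecture that every monotone norm has such an approximation with polylogarithmic parameters, which would give a polylogarithmic ratio for all of \problem. Our first result shows that no method can achieve this.

\begin{restatable}{thm}{thmWorst}\label{thm:worst}
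For every large $m$ there is a failure family for which every randomized algorithm for \problem{} has worst-case competitive ratio $\Omega(m^{1/3})$. This holds even if each demand has unit size and two allowed locations, and the algorithm may split demands.
\end{restatable}

We therefore turn to the \emph{random-order model}, where an adversary fixes $n$ demands and they arrive in uniformly random order. The algorithm does not know $n$ or $\OPT$. Conditioning on the multiset of demands shows that this model includes i.i.d.\ arrivals from an unknown distribution, the stochastic model of~\cite{MMZ}. To our knowledge, nothing better than the worst-case bound $O(\sqrt m)$ (see Section~\ref{sec:worst}) was known here for general norms. Our main result is an exponential improvement.

\begin{restatable}{thm}{thmNorm}\label{thm:norm}
For every monotone norm, there is an algorithm for \problem{} in the random-order model with expected cost $O(\log^2m)\cdot\OPT$.\footnote{All hidden constants are absolute. In particular, they do not depend on the norm.}
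\end{restatable}

Makespan has ratio $O(\log m)$ even in the worst case, so one might hope to remove a logarithm. This is not possible.

\begin{restatable}{thm}{thmLower}\label{thm:lower}
For every large $m$ there are a failure family and a number $n\le m$ with the following property. For every randomized algorithm there is a distribution such that, on $n$ i.i.d.\ demands from it, the algorithm has expected cost $\Omega\big(\frac{\log^2m}{\log\log m}\big)\cdot\E\,\OPT$.
\end{restatable}

Theorem~\ref{thm:norm} follows from a result that does not involve loads or norms. In a \emph{subadditive assignment problem}, each demand has between $1$ and $d$ \emph{options}. An \emph{assignment} is a set $W$ of pairs (demand, option) with distinct demands. Its cost $f(W)\ge0$ does not depend on the arrival order and satisfies
\[
f(\emptyset)=0,\qquad f(W)\le f(W\cup W')\le f(W)+f(W')
\]
whenever $W$ and $W'$ assign disjoint sets of demands. The algorithm can evaluate $f$ only on assignments of demands that it has seen. Examples include set cover with any monotone subadditive cost on the chosen sets, facility location with any monotone norm of the connection costs, and scheduling with nested norms.

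\begin{restatable}{thm}{thmGeneral}\label{thm:general}
There is a deterministic algorithm that, on every subadditive assignment problem with $n\ge2$ demands in random order, has expected cost $O(\log n\cdot\log(dn))\cdot\OPT$.
\end{restatable}

Finally, we consider a provider that has historical data.

\begin{restatable}{thm}{thmSamples}\label{thm:samples}
Consider a subadditive assignment problem whose $n\ge2$ demands are drawn independently from unknown distributions $\mu_1,\dots,\mu_n$. Given one independent sample from each $\mu_t$ in advance, one can achieve expected cost
\begin{enumerate}
\item[(a)] $O(\log(dn))\cdot\E\,\OPT$ if the distributions are identical;
\item[(b)] $O(\log n\cdot\log(dn))\cdot\E\,\OPT$ in general.
\end{enumerate}
\end{restatable}

Part (a) and Theorem~\ref{thm:lower} separate known from unknown distributions by almost a logarithmic factor.

Our algorithms do not run in polynomial time. With only oracle access to the cost this is unavoidable, since the offline problem contains submodular load balancing, which has no polylogarithmic approximation with polynomially many queries~\cite{SF}. We also do not improve the bounds of~\cite{MMZ} for their model with identical devices.

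\subsection{Technical Overview}

\paragraph{Online Worst-Case {\normalfont(Section~\ref{sec:worst})}.}
We repeat Example~\ref{ex:hedge} for $k$ rounds, with a new hidden bit in each round. If every history of bits had its own locations, one scenario could collect all the mistakes of the algorithm while meeting each offline solution in at most one round. This needs $2^k$ locations. We hash the histories so that $O(k^3)$ locations suffice.

\paragraph{Random-Order Arrivals {\normalfont(Sections~\ref{sec:random}--\ref{sec:norm})}.}
By subadditivity, it is enough to divide the demands into few \emph{groups}, each assigned at cost $O(\OPT)$. A group should accept a demand only if this leaves it able to accept others. We measure this by the probability that the group could also accommodate a random subset of the \emph{past} demands. Each demand goes to the first group where this probability drops by a factor of at most $4d$.

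The difficulty is overfitting. A group may stay compatible with the past and yet reject the future, and there are too many offline solutions for a union bound. Our main tool, the Extension Lemma, handles this for an arbitrary set family. It says that if a random subset of a sample lies in the family with probability $e^{-D}$, then all but $O(D)$ of the held-out elements can be added, one at a time, with only a constant-factor loss in this probability. The bound has an exponential tail, so a union bound over the possible contents of a group is affordable. It follows that a group with $w$ demands rejects only $O(w\log(dn))$ of the upcoming ones. Since these arrive at random times, the sizes of successive groups decay factorially. Hence $O(\log(dn))$ groups last while the length of the input doubles.

\paragraph{Stochastic Lower Bound {\normalfont(Section~\ref{sec:lower})}.}
We use $\Theta(\log m)$ classes of demands with geometrically decreasing probabilities, so that the classes are first seen at different time scales. Choosing a location forces the algorithm to guess some hidden keys, and locations with conflicting guesses can fail together. A location can encode only $\log m$ bits. We arrange the keys in a hierarchy, fine for the classes that will appear soon and coarse for the later ones, so that these bits force $\Omega(\log m/\log\log m)$ mistakes per class.

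\subsection{Related work}

With $K$ linear constraints, exponential weights give a worst-case ratio of $O(\log K)$~\cite{AAFPW}. This covers single failures but is weak for exponentially many scenarios. Structured norms and their compositions are treated in~\cite{KMS23,KMS24,KMPS}. Polynomial lower bounds for online selection in a known graph are due to Bartal, Fiat and Leonardi~\cite{BFL}. The hashing in Theorem~\ref{thm:worst} is in the spirit of Schulman's tree codes~\cite{Schulman}.

In random order, near-optimal allocations are possible when demands are sufficiently small~\cite{KRTV,AD,GM}. Load balancing in this model has been studied for $\ell_p$ norms~\cite{Molinaro} and makespan~\cite{IKLPP}. We treat very small demands by the re-solving rule of Kesselheim et al.~\cite{KRTV}. Gupta, Kehne and Levin~\cite{GKL} obtain a logarithmic ratio for random-order set cover with additive costs. Planning the next $N$ demands from the previous $N$ is standard in stochastic packing~\cite{RT,LL,MMZ}. Those algorithms put a new demand in the slot of a larger old one, which is not possible here because demands need not be comparable.

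The work closest to our upper bound is Rubinstein's~\cite{Rubinstein}, on secretary problems and prophet inequalities with arbitrary downward-closed constraints. The idea of accepting an element when it does not reduce the probability of a feasible extension too much comes from there. That work selects a logarithmic fraction of the optimum, whereas we must serve every demand. This is why we need to bound the number of rejections in terms of the current size of a group. Our proofs also use two standard devices: the Occam argument from learning theory~\cite{BEHW}, and the random exchange of a sample with the real value~\cite{RWW}.

\section{\problem{} in the Online Worst-Case Model}\label{sec:worst}

In this section we prove the polynomial lower bound, restated here.

\thmWorst*

\subsection{Construction}

Let $k=\lfloor(m/32)^{1/3}\rfloor$. We use the $32k^3$ locations
\[
(t,i,c,b)\in[k]\times[k]\times[16k]\times\{0,1\},
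\]
and leave the others idle. For every binary string $u$ of length less than $k$ and every $i\in[k]$, we fix below a hash value $h(u,i)\in[16k]$. For $\omega\in\{0,1\}^k$, let $\omega_{<t}$ denote its first $t-1$ bits, and define
\begin{align*}
R(\omega)&=\{(t,i,h(\omega_{<t},i),\omega_t): t,i\in[k]\},\\
F(\omega)&=\{(t,i,h(\omega_{<t},i),1-\omega_t): t,i\in[k]\}.
\end{align*}
The failure family consists of the singletons and the sets $F(\omega)$. The instance for $\omega$ has $k$ rounds. In round $t$, for each $i\in[k]$, a unit demand arrives that is allowed on the two locations $(t,i,h(\omega_{<t},i),b)$, $b\in\{0,1\}$.

\subsection{Analysis}

\begin{lemma}\label{lem:hash}
The hash values can be chosen so that $|R(\omega)\cap F(\omega')|\le2k$ for all $\omega,\omega'$.
\end{lemma}

\begin{proof}
Choose them independently and uniformly. If $\omega=\omega'$, the intersection is empty. Otherwise let $s$ be the first position where the strings differ. Rounds before $s$ contribute nothing, and round $s$ contributes $k$. A pair $(t,i)$ with $t>s$ contributes only if $h(\omega_{<t},i)=h(\omega'_{<t},i)$. These are at most $k^2$ independent events of probability $1/(16k)$. At least $k$ of them occur with probability at most $\binom{k^2}{k}(16k)^{-k}\le(e/16)^k<4^{-k}$. Now take a union bound over the $4^k$ pairs of strings.
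\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:worst}]
Assigning the demands to $R(\omega)$ shows that $\OPT\le2k$ for every $\omega$. Choose $\omega$ uniformly at random. The input up to the end of round $t$ is independent of $\omega_t$. So, in expectation, half of the load assigned in that round lands in $F(\omega)$. The expected cost of the algorithm is therefore at least $k^2/2$, and its ratio is at least $k/4$ for some $\omega$.
\end{proof}

The same proof applies to the utilization objective of~\cite{MMZ}. With a fixed reserve of $2k$, all $k^2$ demands can be served offline. An online algorithm serves at most $4k$ in expectation, even if it may reject demands. The proof also applies to online fractional covering with a norm objective and constraints $x_i+x_j\ge1$.

For comparison, ratio $O(\sqrt m)$ is always achievable. The John ellipsoid of a monotone norm is invariant under sign changes, so the norm is within a factor $\sqrt m$ of a weighted $\ell_2$ norm. For that norm the greedy algorithm is $O(1)$-competitive~\cite{AAGKKV}. We leave open the exact exponent, between $1/3$ and $1/2$, for randomized algorithms.

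\section{Polylogarithmic Ratio in the Random-Order Model}\label{sec:random}

We now consider an arbitrary subadditive assignment problem. For a set $S$ of demands, let $\OPT(S)$ be the least cost of an assignment of $S$. Note that $\OPT(S)$ is monotone in $S$.

\thmGeneral*

\subsection{Algorithm}

Fix a budget $\lambda>0$ and a set $P$ of past demands, called the \emph{pool}. A set $S$ of demands is \emph{compatible} with an assignment $W$ if it contains no demand of $W$ and has an assignment $\sigma$ with $f(W\cup\sigma)\le\lambda$. Define
\[
V(W)=\Pr_S(S\text{ is compatible with }W),
\]
where $S$ contains each demand of $P$ independently with probability $\frac14$. We say that $W$ \emph{accepts} a new demand $r$ if $r$ has an option $e$ with
\begin{equation}\label{eq:accept}
V(W\cup\{(r,e)\})\ge\frac{V(W)}{4d}.
\end{equation}
Otherwise $W$ \emph{rejects} $r$.

\paragraph{OneBudget($\lambda$):}
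The procedure halts as soon as the optimum of the demands seen, including the current one, exceeds $\lambda$. Until then it does the following.
\begin{enumerate}
\item Give the first demand its cheapest option, in a group by itself.
\item For $N=1,2,4,\dots$, run a phase:
\begin{enumerate}
\item Let the pool $P$ be the first $N$ demands. Start a new list $W_1,W_2,\dots$ of empty assignments, called \emph{groups}.
\item For each of the next $N$ demands $r$, find the first group $W_j$ that accepts it. Give $r$ an option $e$ satisfying \eqref{eq:accept} for $W_j$, and add $(r,e)$ to $W_j$.
\end{enumerate}
\end{enumerate}

\paragraph{SampleFit:}
When a demand arrives, compute the optimum of all demands seen so far. If it is zero, give the demand an option that has zero cost on its own. Otherwise round it up to $\lambda=2^i$ with $i\in\mathbb Z$, simulate $\onebudget(\lambda)$ from the start of the input, and use its decision for the current demand.

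\subsection{Analysis}

We first check that \onebudget{} is well defined. If it has not halted when $r$ arrives, then $S\cup\{r\}$ has an assignment of cost at most $\lambda$ for every $S\subseteq P$. Hence $V(\emptyset)=1$ and $\sum_eV(\{(r,e)\})\ge1$, so \emph{an empty group accepts every demand}. By \eqref{eq:accept}, every group satisfies
\begin{equation}\label{eq:invariant}
V(W)\ge(4d)^{-|W|}.
\end{equation}
In particular, some set is compatible with $W$, and so $f(W)\le\lambda$. It remains to count the groups.

\paragraph{Main component {\normalfont(Section~\ref{sec:extension})}:}
The following lemma lets us pass from the pool to unseen demands.

\begin{restatable}[Extension Lemma]{lemma}{lemExt}\label{lem:ext}
Let $\Omega$ be a finite set and let $\cA\subseteq2^\Omega$. Put each element of $\Omega$ independently in $Q$ with probability $\theta\le\frac23$, and in $P$ otherwise. Given $P$, let $S$ contain each element of $P$ independently with probability $\frac14$, and define
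\[
V=\Pr_S(S\in\cA),\qquad \Bad=\Big\{r\in Q:\ \Pr_S(S\cup\{r\}\in\cA)<V/4\Big\}.
\]
Then $\E\big[V^{27}\,(9/8)^{|\Bad|/2}\big]\le1$.
\end{restatable}

We use it to bound the number of groups in one phase.

\begin{lemma}\label{lem:phase}
Consider the phase with pool size $N<n$, and let $K=\min\{2N,n-N\}$. The expected number of nonempty groups in this phase is $O(\log(2dN))$ if $K=2N$, and $O(\log(2N)\log(2dN))$ otherwise.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Fix $\lambda$, and let $G_\lambda$ be the number of nonempty groups when $\onebudget(\lambda)$ is run on the whole input. There are $O(\log n)$ phases. A phase with $K<2N$ has $n/3<N<n$, so there are at most two of those. By Lemma~\ref{lem:phase},
\begin{equation}\label{eq:groups}
\E\,G_\lambda=O(\log n\cdot\log(dn)).
\end{equation}
\samplefit{} only uses budgets $\lambda<2\,\OPT$. Its decisions under budget $\lambda$ are contained in $G_\lambda$ groups, each of cost at most $\lambda$. By monotonicity and subadditivity, its total cost is at most $\sum_\lambda\lambda G_\lambda$, summed over powers of two below $2\,\OPT$. These powers add up to at most $4\,\OPT$, and the theorem follows.
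\end{proof}

\subsubsection{Proof of Lemma~\ref{lem:phase}}

Condition on the set $\Omega$ of the first $N+K$ demands. The pool $P$ is a uniformly random $N$-subset of $\Omega$. Let $Q=\Omega\setminus P$. For an assignment $W$ of some demands of $\Omega$, let $\cA(W)$ be the family of subsets of $\Omega$ compatible with $W$. This family does not depend on $P$. Let $\Bad(W)$ be the set that Lemma~\ref{lem:ext} defines for it. For a demand $r\in Q$ not assigned by $W$,
\[
\sum_eV(W\cup\{(r,e)\})\ge\Pr_S(S\cup\{r\}\in\cA(W)).
\]
Therefore $W$ can reject $r$ only if $r\in\Bad(W)$.

\begin{claim}\label{claim:few}
Let $\kappa=C\log(2dN)$ for a large enough constant $C$. With probability at least $1-1/N$ over $P$, every nonempty $W$ that satisfies \eqref{eq:invariant} has $|\Bad(W)|\le\kappa|W|$.
\end{claim}

\begin{proof}
Take $\theta=K/(N+K)\le\frac23$. Our split of $\Omega$ is the split of Lemma~\ref{lem:ext} conditioned on $|Q|=K$. Since $K$ is the mode of $|Q|$, this event has probability at least $1/(N+K+1)\ge1/(4N)$. For a fixed $W$ of size $w$, Markov's inequality gives
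\[
\Pr\Big(V(W)\ge(4d)^{-w}\ \text{ and }\ |\Bad(W)|>\kappa w\Big)\le4N\,(4d)^{27w}\,(9/8)^{-\kappa w/2}.
\]
There are at most $(3Nd)^w$ assignments of size $w$. Summing over them and over $w\ge1$ gives at most $1/N$ when $C$ is large.
\end{proof}

The phase has at most $N$ nonempty groups, so the exceptional pools contribute at most $1$ to the expectation. Fix a pool for which the claim holds. The demands of $Q$ still arrive in uniformly random order.

For $0\le t\le\min\{N,K\}$, let $w_j(t)$ be the expected size of $W_j$ after $t$ steps of the phase. If the procedure has halted, the groups simply stay unchanged. A demand enters $W_{j+1}$ only if $W_j$ rejects it. In that case $W_j$ is nonempty and the demand lies in $\Bad(W_j)$. The demand at step $t$ is uniform among $K-t+1$ candidates, so
\[
w_{j+1}(t)-w_{j+1}(t-1)\le\frac{\kappa\,w_j(t-1)}{K-t+1}.
\]
Let $H_t=\sum_{u=1}^t1/(K-u+1)$. We claim that $w_{j+1}(t)\le N(\kappa H_t)^j/j!$. For $j=0$ this says $w_1(t)\le N$. For $j\ge1$, induction gives
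\[
w_{j+1}(t)\le N\kappa^j\sum_{u=1}^t(H_u-H_{u-1})\frac{H_{u-1}^{\,j-1}}{(j-1)!}
\le N\kappa^j\int_0^{H_t}\frac{z^{j-1}}{(j-1)!}\,dz=\frac{N(\kappa H_t)^j}{j!}.
\]

Let $H$ be the value of $H_t$ at the end of the phase. For $j\ge6\kappa H$, the bound $j!\ge(j/e)^j$ shows that $W_{j+1}$ is nonempty with probability at most $N2^{-j}$. So the expected number of nonempty groups is at most $6\kappa H+\log_2N+O(1)$. If $K=2N$ then $H\le1$, and in any case $H\le1+\ln(2N)$. This concludes the proof of Lemma~\ref{lem:phase}.

\section{The Extension Lemma}\label{sec:extension}

\lemExt*

The set $\Bad$ depends on all of $P$, so we cannot directly treat $P$ and $Q$ symmetrically. We therefore generate $S$ in two steps: $X$ is a uniformly random subset of $P$, and $S$ is a uniformly random subset of $X$. We define a version of $\Bad$ that depends only on $X$, and use the elements of $P\setminus X$ to estimate its size.

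\begin{proof}
For $X\subseteq\Omega$ and $r\in\Omega\setminus X$, let
\[
U(X)=\frac{|\{S\subseteq X:S\in\cA\}|}{2^{|X|}},\qquad
U_r(X)=\frac{|\{S\subseteq X:S\cup\{r\}\in\cA\}|}{2^{|X|}},
\]
and let $B(X)=\{r\in\Omega\setminus X:U_r(X)<U(X)/2\}$. Note that
\begin{equation}\label{eq:U}
U(X\cup\{r\})=\tfrac12\big(U(X)+U_r(X)\big).
\end{equation}

\paragraph{Comparing $P$ and $Q$.}
Given $X$, the set $B(X)$ is fixed. Each of its elements lies independently in $Q$ with probability $\frac{2\theta}{1+\theta}\le\frac45$, and in $P$ otherwise. Since $\frac45\cdot\frac98+\frac15\cdot\frac12=1$, the random variable
\[
Z=(9/8)^{|B(X)\cap Q|}\,2^{-|B(X)\cap P|}
\]
has $\E Z\le1$. It now suffices to prove, for every $P$ with $V>0$, that
\begin{equation}\label{eq:goal}
\E[Z\mid P]\ge V^{27}(9/8)^{|\Bad|/2}.
\end{equation}
Fix such a $P$. Since $V$ is the average of $U(X)$ over $X\subseteq P$, the weights $\nu(X)=2^{-|P|}U(X)/V$ form a probability distribution on the subsets of $P$. We estimate both exponents in $Z$ under $\nu$.

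\paragraph{Elements of $Q$.}
For $r\in\Bad$ we have
\[
\frac V4>2^{-|P|}\sum_{X\subseteq P}U_r(X)\ge\frac V2\Pr_{X\sim\nu}(r\notin B(X)).
\]
Thus $r\in B(X)$ with $\nu$-probability at least $\frac12$, and
\begin{equation}\label{eq:inQ}
\E_\nu|B(X)\cap Q|\ge|\Bad|/2.
\end{equation}

\paragraph{Elements of $P$.}
Consider $Y\subseteq P$ with $U(Y)>0$. Call $r\in Y$ \emph{light} in $Y$ if it belongs to less than a third of the members of $\cA\cap2^Y$. Let $\ell(Y)$ be the number of light elements. A uniformly random member of $\cA\cap2^Y$ has entropy $|Y|+\log_2U(Y)$. The indicator of a light element has entropy at most $\log_23-\frac23<\frac{12}{13}$, and every other indicator has entropy at most $1$. Subadditivity of entropy gives
\[
\ell(Y)\le13\log_2(1/U(Y)).
\]
If $r\in B(X)\cap P$, then $r$ is light in $Y=X\cup\{r\}$, because $U_r(X)/(U(X)+U_r(X))<\frac13$. Moreover $\nu(X)\le2\nu(Y)$ by \eqref{eq:U}. Summing over all such pairs $(X,r)$ yields
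\begin{equation}\label{eq:inP}
\E_\nu|B(X)\cap P|\le2\,\E_{Y\sim\nu}\,\ell(Y)\le26\,\E_{Y\sim\nu}\log_2\frac1{U(Y)}\le26\log_2\frac1V.
\end{equation}
The last step uses Jensen's inequality and $\E_\nu[1/U]\le1/V$.

\paragraph{Putting it together.}
Since $U\le1$, we have $\E[Z\mid P]\ge\E[U(X)Z\mid P]=V\,\E_\nu Z$. By Jensen's inequality, \eqref{eq:inQ} and \eqref{eq:inP},
\[
\E_\nu Z\ge(9/8)^{|\Bad|/2}\,V^{26}.
\]
This proves \eqref{eq:goal} and the lemma.
\end{proof}

\section{Removing the Dependence on the Number of Demands}\label{sec:norm}

\problem{} is a subadditive assignment problem with $d\le m$, but $n$ may be much larger than $m$. We show that only polynomially many demands need to go through \onebudget.

\thmNorm*

Rescale the coordinates, and the sizes with them, so that each standard basis vector has norm $1$. Then $\|x\|_\infty\le\|x\|\le\|x\|_1$. Writing $c(r)=\min_is_{ri}$, every set $S$ of demands satisfies
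\begin{equation}\label{eq:volume}
\sum_{r\in S}c(r)\le m\,\OPT(S).
\end{equation}

\subsection{Algorithm}

We choose the budget $\lambda$ as in \samplefit{} and only change the procedure that is run with that budget. Call a demand $r$ \emph{large} if $c(r)>\lambda/m^3$, and \emph{small} otherwise. An assignment of small demands is \emph{restricted} if it only uses sizes at most $\lambda/m^2$.

\begin{enumerate}
\item Run $\onebudget(\lambda)$ on the subsequence of large demands.
\item When a small demand arrives, choose a uniformly random optimal restricted assignment of all the small demands seen so far. Give the new demand its location in that assignment.
\end{enumerate}

\subsection{Analysis}

Fix a power of two $\lambda<2\,\OPT$. For this fixed value, both subsequences are in uniformly random order. We bound the cost of the decisions made while the optimum of the demands seen is at most $\lambda$.

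\paragraph{Large demands.}
By \eqref{eq:volume}, at most $m^4$ large demands arrive during this time. Apply \eqref{eq:groups} to the first $m^4$ large demands, or to all of them if there are fewer. Their expected cost is $O(\lambda\log^2m)$.

\paragraph{Small demands.}
Let $\OPT'(S)$ be the restricted optimum of a set $S$ of small demands. Using the cheapest locations shows that $\OPT'(S)\le\sum_{r\in S}c(r)$. Suppose that $\OPT(S)\le\lambda$. An optimal assignment then has total load at most $m\lambda$, so at most $m^3$ of its demands use a size above $\lambda/m^2$. Moving these to their cheapest locations shows that $\OPT'(S)\le2\lambda$.

Let $n'$ be the number of small demands in the instance, and let $S_t$ be the set of the first $t$ of them. If $\OPT'(S_t)\le2\lambda$, let $z_t$ be the load vector added by the $t$th small demand, and let $x_t$ be the average load vector of the optimal restricted assignments of $S_t$. Otherwise set $z_t=x_t=0$. By the previous paragraph, it suffices to bound $\E\|\sum_tz_t\|$.

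By \eqref{eq:volume}, $\E\|x_t\|\le\min\{2\lambda,\,tm\,\OPT/n'\}$. Splitting the sum at $t=2\lambda n'/(m\,\OPT)$ gives
\[
D:=\sum_{t\le n'}\frac{\E\|x_t\|}{t}\le2\lambda\Big(2+\ln\frac{m\,\OPT}{\lambda}\Big).
\]
Now reveal the order backwards. Given $S_t$ and all later small demands and decisions, the $t$th small demand is uniform in $S_t$. So $z_t$ has conditional expectation $x_t/t$, and $\Delta=\sum_t(z_t-x_t/t)$ is a sum of martingale differences. Using $\|x_t\|_1\le m\|x_t\|$, we get
\[
\E\|\Delta\|_2^2\le\sum_t\E\|z_t\|_2^2\le\frac{\lambda}{m^2}\sum_t\frac{\E\|x_t\|_1}{t}\le\frac{\lambda D}{m}.
\]
Since $\|\Delta\|\le\sqrt m\,\|\Delta\|_2$, it follows that $\E\|\sum_tz_t\|\le D+\sqrt{\lambda D}$.

\paragraph{Total cost.}
The decisions made with budget $\lambda$ have expected cost $O\big(\lambda\log^2m+\lambda\ln(m\,\OPT/\lambda)\big)$. Summing over the powers of two below $2\,\OPT$ gives $O(\log^2m)\cdot\OPT$. This concludes the proof of Theorem~\ref{thm:norm}.

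\section{Lower Bound in the Stochastic Model}\label{sec:lower}

\thmLower*

\subsection{Construction}

Let $L$ be a large integer, and set $w=\lceil L/\log_2L\rceil$, $M=Lw$ and $q=L^5$. We may assume $w\ge8\sqrt L$. Let $t_0=0$, let $t_a=w\cdot64^a$ for $a\in[L]$, and let $n=t_L$.

\paragraph{Types and blocks.}
There are $M$ \emph{types}, and type $i\in[M]$ has \emph{class} $a(i)=\lceil i/w\rceil$. For each $g=0,\dots,\lfloor\log_4L\rfloor$, partition $[M]$ into intervals of length $8^g$, the last one possibly shorter. These are the \emph{blocks} of level $g$. Blocks of different levels are regarded as distinct. Let $\cC_a$ contain, for every $g$, the blocks of level $g$ that contain a type whose class lies in $[a,a+4^{g+1})$. Every block containing $i$ belongs to $\cC_{a(i)}$, and for large $L$,
\[
|\cC_a|\le\sum_g\Big(\frac{4^{g+1}w}{8^g}+2\Big)\le9w .
\]

\paragraph{Locations and scenarios.}
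A location is a triple $(i,z,\gamma)$ consisting of a type $i$, a label $z\in[n^2]$, and a \emph{guess} $\gamma:\cC_{a(i)}\to[q]$. Two locations \emph{conflict} if their guesses differ on a block where both are defined. The failure family consists of all sets of pairwise conflicting locations.

The number of locations is at least $n$ and at most $Mn^2q^{9w}=2^{O(L)}$. After adding idle locations, we can therefore take $L=\Theta(\log m)$. This gives $M=\Theta(\log^2m/\log\log m)$.

\paragraph{Distributions.}
Given a \emph{key} $\theta_\beta\in[q]$ for each block $\beta$, define a distribution $\mu_\theta$ as follows. With probability $1/t_{a(i)}$ the demand has type $i$, together with a uniformly random label $z$. It then has unit size, and is allowed on the locations $(i,z,\gamma)$ such that $\gamma(\beta)=\theta_\beta$ for all blocks $\beta\ni i$. These probabilities add up to $\sum_a64^{-a}<1$, and with the remaining probability the demand has size zero. Note that a demand reveals only the keys of the blocks containing its type.

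\subsection{Analysis}

\paragraph{Value of $\OPT$.}
Assign each unit demand to the location whose guess agrees with $\theta$ everywhere. No two of these locations conflict, so the cost is the largest load on a single location. This is at most one plus the number of pairs of demands with the same label. Hence $\E\,\OPT\le1+\binom n2/n^2\le\frac32$ for every $\theta$.

\paragraph{Value of the algorithm.}
Consider a type $i$ of class $a$ and an integer $0\le j<a$. Let $\beta(i,j)$ be the block of level $\lfloor\log_4(j+1)\rfloor$ containing $i$. Then $\beta(i,j)\in\cC_{a-j}$, and $\beta(i,j)=\{i\}$ for $j\le2$. Call $i$ \emph{fresh} if
\begin{enumerate}
\item[(i)] for each $1\le j<a$, no type in $\beta(i,j)$ arrives by time $t_{a-j}$; and
\item[(ii)] type $i$ arrives during $(t_{a-1},t_a]$.
\end{enumerate}
In particular, the \emph{first} arrival of a fresh type of class $a$ lies in $(t_{a-1},t_a]$.

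\begin{claim}\label{claim:fresh}
Every type is fresh with probability at least $\frac14$.
\end{claim}

\begin{proof}
The block $\beta(i,j)$ has at most $(j+1)^{3/2}\le(j+1)w/8$ types. For $j\ge3$, all of them have class at least $a-\lceil(j+1)/8\rceil\ge a-j/2$. The bound $a-j/2$ also holds for $j\le2$, where the block is $\{i\}$. Each of these types therefore arrives by time $t_{a-j}$ with probability at most $64^{-j/2}$. So (i) fails with probability at most $\sum_{j\ge1}(j+1)^{3/2}8^{-j}<\frac12$. Event (ii) depends on later arrivals only, and has probability at least $1-e^{-63/64}>\frac12$.
\end{proof}

Now choose the keys independently and uniformly. Condition on the sequence of types and labels, and on the random bits of the algorithm. This determines the fresh types and leaves the keys independent and uniform.

\begin{claim}\label{claim:conflict}
With probability at least $\frac12$, the locations chosen at the first arrivals of the fresh types conflict pairwise.
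\end{claim}

\begin{proof}
Let $i$ and $i'$ be fresh, with $i$ arriving first, and let $\gamma$ and $\gamma'$ be the guesses chosen at their first arrivals. Then $j=a(i')-a(i)\ge0$. The block $\beta=\beta(i',j)$ belongs to $\cC_{a(i)}$, so $\gamma(\beta)$ is defined. When $\gamma$ is chosen, no type in $\beta$ has arrived. For $j=0$ this is because $\beta=\{i'\}$, and for $j\ge1$ it follows from (i) for $i'$. Thus $\gamma(\beta)=\theta_\beta$ with probability $1/q$. On the other hand, $\gamma'(\beta)=\theta_\beta$ always, since $i'\in\beta$. By a union bound, some pair fails to conflict with probability at most $M^2/q\le\frac12$.
\end{proof}

When the event of Claim~\ref{claim:conflict} holds, these locations form a scenario, so the cost is at least the number of fresh types. By Claim~\ref{claim:fresh}, the expected cost is at least $M/8$. The same bound then holds for some fixed $\theta$, and the ratio on $\mu_\theta$ is at least $M/12$. This concludes the proof of Theorem~\ref{thm:lower}.

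\appendix

\section{Additional Results for Arrivals with Samples}\label{app:samples}

\thmSamples*

In both parts we choose the budget as in \samplefit, counting the samples among the demands seen. So it suffices to fix $\lambda$ and to bound the expected number of groups, each of cost at most $\lambda$, that are used while the optimum of these demands is at most $\lambda$.

\subsection{Identical distributions}

Run a single phase of $\onebudget(\lambda)$ with the $n$ samples as its pool. For the analysis, append $n$ further i.i.d.\ demands to the input, and condition on the multiset $\Omega$ of all $3n$ demands. Lemma~\ref{lem:phase} with $N=n$ and $K=2n$ bounds the expected number of groups by $O(\log(dn))$. All budgets used are below $2\,\OPT(\Omega)$, and subadditivity gives $\E\,\OPT(\Omega)\le3\,\E\,\OPT$. This proves part (a).

\subsection{Non-identical distributions}

Pair the $t$th real demand with the sample from $\mu_t$, and condition on the $n$ unordered pairs. Independent fair coins then decide which member of each pair is the sample.

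\paragraph{Algorithm.}
A \emph{$t$-hybrid} consists of either member of each of the first $t$ pairs, together with the samples from the remaining pairs. It \emph{extends} an assignment $W$ if it has an assignment that contains $W$ and costs at most $\lambda$.

When demand $t$ arrives, count for each group the $t$-hybrids that extend it. Let $a_t$ be the number that use the sample of pair $t$, and let $b_t$ be the number that use the real demand. The group accepts if $b_t\ge a_t/2$. Add the demand to the first group that accepts it, with the option that keeps the largest number of extending hybrids. An empty group always accepts, since it has $a_t=b_t=2^{t-1}$.

\paragraph{Analysis.}
Follow one group. Let $Z_t$ be the number of $t$-hybrids that extend it after step $t$, so $Z_0=1$ and $a_t=Z_{t-1}$. If demand $t$ is not added to the group, then $Z_t=a_t+b_t$. If it is added, then $Z_t\ge b_t/d\ge(a_t+b_t)/(3d)$. In particular $Z_t>0$, so the group costs at most $\lambda$.

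Let $p_t=a_t/(a_t+b_t)$, so that the group rejects exactly when $p_t>\frac23$. Let $\tau$ be the last step performed and let $W$ be the final contents of the group. Since $Z_\tau\le2^\tau$,
\begin{equation}\label{eq:shares}
\prod_{t\le\tau}2p_t\ge(3d)^{-|W|}.
\end{equation}

Now fix in advance a time $\tau$ and a nonempty assignment $W$ of members of distinct pairs. Define $a_t,b_t,p_t$ using the part of $W$ in the pairs before $t$, with $p_t=\frac12$ if $a_t=b_t=0$. The unordered pair $\{p_t,1-p_t\}$ depends only on the coins after $t$, and coin $t$ selects $p_t$ from it. Let $Y_t=1.01\sqrt{2p_t}$ if $p_t>\frac23$, and $Y_t=\sqrt{2p_t}$ otherwise.

The quantity $\frac12(\sqrt{2p}+\sqrt{2-2p})$ is at most $1$, and is below $0.99$ for $p\notin[\frac13,\frac23]$. So $Y_t$ has expectation at most $1$ given the later coins. Integrating out the coins in the order $1,2,\dots,\tau$ gives $\E\prod_{t\le\tau}Y_t\le1$. By Markov's inequality, the probability that \eqref{eq:shares} holds and more than $\kappa|W|$ steps have $p_t>\frac23$ is at most
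\[
(3d)^{|W|/2}\,1.01^{-\kappa|W|}.
\]

There are at most $n(2nd)^w$ choices of $(\tau,W)$ with $|W|=w$. Take $\kappa=C\log(2dn)$ for a large constant $C$. Then, with probability at least $1-1/n$, every group rejects at most $\kappa$ times as many demands as it finally contains.

On this event, let $n_j$ be the number of demands in the groups $j,j+1,\dots$. We have $n_{j+1}\le\kappa(n_j-n_{j+1})$, that is, $n_{j+1}\le\frac{\kappa}{\kappa+1}n_j$. So there are $O(\kappa\log n)$ nonempty groups. The complementary event adds at most $1$ to the expectation. Finally, the expected optimum of the samples and real demands together is at most $2\,\E\,\OPT$. This proves part (b).

\end{document}
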